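\documentclass[11pt]{amsart}

\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\bar}{\overline}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\dr}{\partial}
\newcommand{\1}{\mathbf{1}}
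\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[On the Hamilton--Jacobi conjecture for spin glasses]{On the Hamilton--Jacobi conjecture for spin glasses with non-convex interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The limit free energy of a vector spin glass is a critical value of an explicit functional. It has been conjectured that this value is the one given by the viscosity solution of a Hamilton--Jacobi equation. We show that the conjecture is false, already for the bipartite model with independent two-valued spins. We also show that it is true for multi-species models whose initial condition is convex in the logarithm of the path, and that the limit free energy is then the largest critical value. This class contains the models with $\pm1$ spins and arbitrary external fields.
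\end{abstract}

\maketitle

\section{Introduction}

\subsection{Informal summary of the main results}

Let $D\ge1$ be an integer and let $P_1$ be a probability measure on $[-1,1]^D$. We regard $P_N=P_1^{\otimes N}$ as a measure on $D$-by-$N$ matrices $\sigma$, with rows $\sigma_1,\ldots,\sigma_D$. Let $H_N$ be a centered Gaussian field with covariance
\begin{equation*}
\E[H_N(\sigma)H_N(\tau)]=N\xi\Big(\frac{\sigma\tau^\intercal}{N}\Big),
\end{equation*}
where $\xi:\R^{D\times D}\to\R$ is the sum of an absolutely convergent power series and $\xi(0)=0$. No convexity is required of $\xi$. The basic non-convex example is the \emph{bipartite model}, in which
\begin{equation}\label{e.bipartite}
D=2,\qquad \xi(A)=A_{11}A_{22},\qquad H_N(\sigma)=\frac1{\sqrt N}\sum_{i,j=1}^NJ_{ij}\sigma_{1,i}\sigma_{2,j},
\end{equation}
with independent standard Gaussians $J_{ij}$. We study the large-$N$ limit of the free energy
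\begin{equation}\label{e.FN0}
\bar F_N(t,0):=-\frac1N\E\log\int\exp\Big(\sqrt{2t}H_N(\sigma)-tN\xi\Big(\frac{\sigma\sigma^\intercal}{N}\Big)\Big)\,\d P_N(\sigma).
\end{equation}

Chen and Mourrat \cite{CM} proved that the limit, if it exists, is a critical value of an explicit functional. The limit is now known to exist \cite{Ho}, and it has been expressed as a minimum over empirical spin distributions \cite{CHI}. The functional may have several critical values, and the theorem of \cite{CM} does not say which one is correct. A conjecture of Mourrat \cite{M21,M22,M23} proposes an answer: the limit should be $f(t,0)$, where $f$ is the viscosity solution of a Hamilton--Jacobi equation whose initial condition is the free energy of one spin. This is Conjecture~1.2 of \cite{CHI}, where it is listed as open.

Our first result is that the conjecture is false for the bipartite model. In the example, most spins are near $0$ and a few are near $1$. The free energy is bounded below by the minimum of an entropy cost over the two densities of large spins, subject to a non-convex constraint. The viscosity solution obeys a comparison principle, which allows us to average two different pairs of densities at an intermediate time. This produces an upper bound on $f$ that is strictly below the constrained minimum.

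Our second result is that the conjecture is true for multi-species models with $\pm1$ spins in arbitrary external fields, and for some other spin distributions. For these models we obtain a simple selection rule: the limit free energy is the \emph{largest} critical value. The reason is that both $\xi$ and the initial condition are convex functions of the logarithms of their arguments.

\subsection{Precise statement of the main results}

We use the setting of \cite{CM}. Let $S^D$ be the space of symmetric $D$-by-$D$ matrices, with the entrywise scalar product $A\cdot B$, ordered by the cone $S^D_+$ of positive semi-definite matrices. Let $\cQ$ be the set of right-continuous increasing paths $q:[0,1)\to S^D_+$, and let $\cQ_r:=\cQ\cap L^r$. The words ``increasing'' and ``decreasing'' are meant in the wide sense. We write $\la\cdot,\cdot\ra$ for the scalar product of $L^2=L^2([0,1];S^D)$.

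Consider a step path
\begin{equation}\label{e.step}
q=\sum_{j=0}^nq_j\1_{[\zeta_j,\zeta_{j+1})},\qquad 0=\zeta_0<\cdots<\zeta_{n+1}=1,\qquad 0=q_{-1}\le q_0\le\cdots\le q_n.
\end{equation}
Let $g_0,\ldots,g_n$ be independent $D$-by-$N$ matrices, where the columns of $g_j$ are independent centered Gaussian vectors with covariance $q_j-q_{j-1}$. Let $\E_j$ be the expectation over $g_j$. We set $W:=g_0+\cdots+g_n$ and, for positive random variables $Y$,
\begin{equation}\label{e.T}
T_0Y:=\exp(\E_0\log Y),\qquad T_jY:=(\E_jY^{\zeta_j})^{1/\zeta_j}\quad(j\ge1),\qquad T:=T_0T_1\cdots T_n.
\end{equation}
The enriched free energy is
\begin{equation*}
\bar F_N(t,q):=-\frac1N\E\log T\int e^{\sqrt{2t}H_N(\sigma)-tN\xi(\sigma\sigma^\intercal/N)+\sqrt2W\cdot\sigma-q_n\cdot\sigma\sigma^\intercal}\,\d P_N(\sigma).
\end{equation*}
By \cite[Theorem~2.9]{Pbook}, this agrees with the definition through Poisson--Dirichlet cascades used in \cite{CM}. It extends by continuity to $\R_+\times\cQ_1$. We set $\psi:=\bar F_1(0,\cdot)$, and
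\begin{equation*}
\cJ_{t,q}(q',p):=\psi(q')+\la p,q-q'\ra+t\int_0^1\xi(p).
\end{equation*}
A pair $(q',p)\in\cQ_2\times L^2$ is a \emph{critical point} of $\cJ_{t,q}$ if
\begin{equation}\label{e.crit}
q'=q+t\nabla\xi(p)\qquad\text{and}\qquad p=\dr_q\psi(q'),
\end{equation}
and $\cJ_{t,q}(q',p)$ is then a \emph{critical value}. Throughout, $f$ denotes the Lipschitz viscosity solution of
\begin{equation}\label{e.hj}
\dr_tf-\int_0^1\xi(\dr_qf)=0\quad\text{on }\R_+\times\cQ_2,\qquad f(0,\cdot)=\psi.
\end{equation}
The definition is recalled in Section~\ref{s.prelim}. The following facts are known.

\begin{theorem}[\cite{CHI,CM,Ho,M23}]\label{t.known}
Let $t\ge0$ and $q\in\cQ_2$.
\begin{enumerate}
\item The sequence $\bar F_N(t,q)$ converges; see \cite{Ho} and \cite[Theorem~1.1]{CHI}.
\item Its limit is a critical value of $\cJ_{t,q}$; see \cite[Theorem~1.2]{CM}.
\item Its limit is at least $f(t,q)$; see \cite[Theorem~1.1]{M23} and \cite[Section~4]{CX}.
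\end{enumerate}
\end{theorem}

The conjecture asserts equality in (3). We show that equality can fail, even at $q=0$.

\begin{theorem}[Failure of the conjecture]\label{t.false}
Consider the bipartite model \eqref{e.bipartite}. There exist $t>0$ and probability measures $\pi_1,\pi_2$, each supported on two points of $[-1,1]$, such that for $P_1=\pi_1\otimes\pi_2$,
\begin{equation*}
f(t,0)<\lim_{N\to\infty}\bar F_N(t,0).
\end{equation*}
\end{theorem}

The measures are given in \eqref{e.model}. The proof does not use Theorem~\ref{t.known}, except to write a limit in place of a lower limit.

We next turn to multi-species models. By this we mean that
\begin{equation}\label{e.ms}
P_1=\pi_1\otimes\cdots\otimes\pi_D\qquad\text{and}\qquad\xi(A)=\sum_{\bk\in\{0,1,\ldots\}^D\setminus\{0\}}\mathsf c_\bk\prod_{d=1}^DA_{dd}^{k_d},\qquad\mathsf c_\bk\ge0.
\end{equation}
Species of unequal sizes, with rational proportions, are obtained by repeating coordinates. A path is \emph{diagonal} if its values are diagonal matrices. For a probability measure $\pi$ on $[-1,1]$, we write $\psi_\pi$ for the function $\psi$ associated with $D=1$ and $P_1=\pi$.

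\begin{definition}
The function $\psi_\pi$ is \emph{geometrically convex} if, for all scalar paths $q,r\in\cQ_1$,
\begin{equation*}
\psi_\pi(\sqrt{qr})\le\tfrac12\big(\psi_\pi(q)+\psi_\pi(r)\big).
\end{equation*}
\end{definition}

Since $\psi_\pi$ is increasing, this property is weaker than convexity.

\begin{theorem}[Selection of the critical value]\label{t.select}
Assume \eqref{e.ms}, and that each $\psi_{\pi_d}$ is geometrically convex. For every $t\ge0$ and every diagonal $q\in\cQ_2$,
\begin{equation*}
\lim_{N\to\infty}\bar F_N(t,q)=f(t,q)=\max\big\{\cJ_{t,q}(q',p)\ :\ (q',p)\text{ is a critical point of }\cJ_{t,q}\big\}.
\end{equation*}
\end{theorem}

\begin{theorem}[Geometric convexity]\label{t.geom}
The function $\psi_\pi$ is geometrically convex in each of the following cases:
\begin{enumerate}
\item $\pi$ is any probability measure on $\{-1,1\}$;
\item $\pi$ has an even log-concave density on $[-1,1]$.
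\end{enumerate}
\end{theorem}

Case (1) is that of Ising spins in an arbitrary external field. There $\psi_\pi$ is not convex when the field is large \cite[Section~6]{M21}.

The maximizing critical point also describes the overlaps. In contrast with \cite[Theorem~1.4]{CM}, the next statement involves no perturbation and no differentiability assumption. Let $\la\cdot\ra_N$ be the Gibbs average associated with \eqref{e.FN0}. For two replicas $\sigma,\sigma'$, let $R_d:=\sigma_d\cdot\sigma_d'/N$.

\begin{corollary}[Convergence of the overlaps]\label{c.overlap}
Under the assumptions of Theorem~\ref{t.select}, the function $f(\cdot,0)$ is differentiable on $(0,\infty)$. Let $t>0$, and let $(q',p)$ be a critical point of $\cJ_{t,0}$ with the largest value. Whenever $\mathsf c_\bk>0$, we have
\begin{equation*}
\lim_{N\to\infty}\E\Big\la\prod_{d=1}^DR_d^{k_d}\Big\ra_N=\int_0^1\prod_{d=1}^Dp_{dd}(u)^{k_d}\,\d u.
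\end{equation*}
If every $\mathsf c_\bk$ is positive, then $(R_d)_{d\le D}$ converges in law to $(p_{dd}(U))_{d\le D}$, with $U$ uniform on $[0,1]$.
\end{corollary}

We do not characterize all the models for which the conjecture holds, and Theorem~\ref{t.select} says nothing about non-diagonal paths.

\subsection{Related works}

The conjecture holds when $\xi$ is convex on $S^D_+$ \cite[Theorem~1.1]{CM}, and at high temperature \cite{CI}. Chen, Issa and Mourrat \cite{CIM} proved it for multi-species models with centered $\pm1$ spins by showing that $\psi$ is convex, and the spherical analogue is in \cite{CMsph}. Chen and Mourrat \cite{CMper} proved it for a bipartite model in which one layer carries Ising spins, without assuming that the initial condition of the other layer is convex.

The closest works are \cite{BM} and \cite{CHI}. Boursier and Mourrat \cite{BM} treat $\pm1$ spins with external fields. They write the limit as a minimum, over the magnetizations, of viscosity solutions with constrained initial conditions. Chen, Ho and Issa \cite{CHI} obtain a formula of this type for every $P_1$, the minimum being over empirical measures, and they ask whether it equals $f(t,0)$. Theorem~\ref{t.false} shows that in general it does not. Theorems~\ref{t.select} and~\ref{t.geom} show that it does for $\pm1$ spins in external fields.

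Several ideas below come from earlier work. The plan of combining parts (2) and (3) of Theorem~\ref{t.known} with a convexity property of $\psi$ is from \cite{CIM}. So is the use of diagonal dominance to control the Hessian of $\psi$, which relies there, as here, on a monotonicity property due to Panchenko \cite{P05}. The new points are the logarithmic variables, the bound on the row sums in the presence of a field, and the subsolution of Section~\ref{s.select}. That subsolution has the form of Hopf's formula for concave data \cite{BE}.

For the counterexample, we split the configurations according to their empirical measure, as in \cite{BM,CHI}, and use the fractional moment bound familiar from the random energy model. Roos \cite{Roos} showed that for a Hamiltonian that is neither convex nor concave, a viscosity solution need not be carried by the characteristics. This gives a reason to doubt the conjecture. However, her initial conditions are freely chosen, whereas ours must come from a spin distribution, and we do not use her construction.

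\subsection{Outline of the paper}

Section~\ref{s.prelim} collects the properties of $\psi$ and $f$ that we need. In Section~\ref{s.counter} we construct the counterexample and prove Theorem~\ref{t.false}. Section~\ref{s.geom} contains the proof of Theorem~\ref{t.geom}. In Section~\ref{s.select} we show that $f$ dominates every critical value, and deduce Theorem~\ref{t.select} and Corollary~\ref{c.overlap}. The last two sections are independent of Section~\ref{s.counter}.

\section{The initial condition and the viscosity solution}\label{s.prelim}

This section only recalls known results. They are usually stated for spins in the unit ball, and they transfer to $[-1,1]^D$ by rescaling.

By \cite[Corollary~5.2]{CM}, the function $\psi$ is Lipschitz for the $L^1$ norm and Fr\'echet differentiable on $\cQ_2$. Its derivative $\dr_q\psi(q)$ is a bounded path in $\cQ$, and is a Lipschitz function of $q$ for the $L^2$ norm. When $D=1$, this path takes values in $[0,1]$. In particular, $\psi_\pi$ is increasing for the pointwise order.

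We follow Chen and Xia \cite{CX} for the meaning of \eqref{e.hj}. A \emph{regularization} of $\xi$ is a Lipschitz increasing function $\bar\xi:S^D_+\to\R$ that agrees with $\xi$ on $\{\tr A\le D^2\}$, and such that $A\mapsto\bar\xi(A+B)-\bar\xi(A)$ is increasing for each $B\in S^D_+$. We use the standard choice. For a large constant $C$, it equals $\max\{\xi(A),C(\tr A-D^2)\}$ if $\tr A\le2D^2$, and $C(\tr A-D^2)$ otherwise. If $\xi$ depends only on the diagonal entries of its argument, then so does $\bar\xi$.

Let $\cQ_2^*:=\{y\in L^2:\la y,q\ra\ge0\text{ for all }q\in\cQ_2\}$. For $p\in L^2$, set
\begin{equation}\label{e.H}
\sH(p):=\inf\Big\{\int_0^1\bar\xi(\mu)\ :\ \mu\in\cQ_2,\ \mu-p\in\cQ_2^*\Big\}.
\end{equation}
A continuous function $v$ on $\R_+\times\cQ_2$ is a \emph{subsolution} if $\dr_t\phi\le\sH(\dr_q\phi)$ at every point of $(0,\infty)\times\cQ_2$ where $v-\phi$ has a local maximum, for every smooth $\phi$. A \emph{supersolution} is defined with local minima and the reverse inequality. A viscosity solution is a function that is both.

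\begin{theorem}[{\cite[Sections~3 and~4]{CX}}]\label{t.CX}
The following statements hold.
\begin{enumerate}
\item If $p-p'\in\cQ_2^*$, then $\sH(p)\ge\sH(p')$. If $p\in\cQ_2$, then $\sH(p)=\int_0^1\bar\xi(p)$.
\item There is a unique Lipschitz viscosity solution $f$ with $f(0,\cdot)=\psi$. It does not depend on the regularization.
\item If $v$ is a Lipschitz subsolution, $v'$ is a Lipschitz supersolution, and $v(0,\cdot)\le v'(0,\cdot)$, then $v\le v'$.
\end{enumerate}
\end{theorem}

\section{A bipartite counterexample}\label{s.counter}

In this section we prove Theorem~\ref{t.false}. We first choose the constants by studying a two-dimensional minimization problem. We then bound the free energy from below and $f$ from above.

\subsection{Choice of the parameters}

Let $\ell(r):=r\log r-r+1$ for $r\ge0$. This function is convex and non-negative, and it decreases from $1$ to $0$ on $[0,1]$. For a small $a>0$, we set
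\begin{equation*}
\alpha:=1+a,\qquad c_0:=\alpha\ell(1/\alpha)=a-\log(1+a),\qquad\beta:=\frac{c_0}{\ell(8a)},\qquad k:=\frac{8a^2\beta}{\alpha}.
\end{equation*}
We assume that $a<1/200$, so that $\beta$ and $k$ lie in $(0,1)$. The cost function and the constraint set are
\begin{equation*}
\cC(x,y):=\alpha\ell(x/\alpha)+\beta\ell(y/\beta),\qquad\cF:=\{(x,y)\in\R_+^2:xy\le kx+y\}.
\end{equation*}
The two points that we will average are
\begin{equation*}
(x_1,y_1):=(\alpha,12a\beta)\qquad\text{and}\qquad(x_2,y_2):=(1,\beta).
\end{equation*}

\begin{lemma}[Averaging lowers the cost]\label{l.gap}
If $a$ is small enough, then
\begin{equation*}
\tfrac12\big(\cC(x_1,y_1)+\cC(x_2,y_2)\big)<\inf_\cF\cC.
\end{equation*}
\end{lemma}

\begin{proof}
We have $\cC(x_2,y_2)=c_0$ and $\cC(x_1,y_1)=c_0\,\ell(12a)/\ell(8a)$. Since $\ell'=\log$, we also have $\ell(8a)-\ell(12a)\ge4a\log(1/(12a))$. The left side is therefore at most
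\begin{equation*}
c_0\Big(1-2a\log\frac1{12a}\Big),
\end{equation*}
and it suffices to show that $\cC\ge c_0(1-321a)$ on $\cF$ for small $a$.

Let $(x,y)\in\cF$, and write $\rho:=8a$ and $r:=y/\beta$. If $x\le1$ or $r\le\rho$, then $\cC(x,y)\ge c_0$. We thus assume that $x>1$ and $r>\rho$. The constraint reads $r(x-1)/x\le\rho a/\alpha$. It implies that $x<\alpha$, and then that $x-1\le a\rho/r$. On $(0,\alpha]$, the second derivative of $x\mapsto\alpha\ell(x/\alpha)$ is at least $1/\alpha$. As $c_0\le a^2/2$, we get
\begin{equation*}
\alpha\ell(x/\alpha)\ge\frac{(\alpha-x)^2}{2\alpha}\ge\frac{c_0}{\alpha}\Big(1-\frac\rho r\Big)^2.
\end{equation*}
Hence $\cC(x,y)\ge c_0(F(r)-a)$, where $F(r):=(1-\rho/r)^2+\ell(r)/\ell(\rho)$. There are three cases.
\begin{itemize}
\item If $r\ge1/20$, then $F(r)\ge1-40\rho$.
\item If $2\rho\le r\le1/20$, then $F(r)\ge\frac14+\ell(1/20)\ge1$.
\item If $r=(1+v)\rho$ with $0<v\le1$, set $B:=\rho\log(1/\rho)/\ell(\rho)$. The convexity of $\ell$ gives $F(r)\ge v^2/4+1-vB\ge1-B^2$, and $B^2\le\rho$ for small $a$.
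\end{itemize}
In all cases $F(r)\ge1-320a$, as required.
\end{proof}

The point $(x_1,y_1)$ is not in $\cF$. The next lemma is the weaker constraint that the viscosity solution will have to respect. Let $\tau:=2a$. For $\omega=(\chi_1,\chi_2,\chi_1',\chi_2')\in\{0,1\}^4$, we set
\begin{gather*}
X:=\tfrac12(x_1\chi_1+x_2\chi_2),\qquad Y:=\tfrac12(y_1\chi_1'+y_2\chi_2'),\\
G(\omega):=\frac{1-\tau}2\sum_{i=1}^2x_iy_i\chi_i\chi_i'+\tau XY-kX-Y.
\end{gather*}

\begin{lemma}\label{l.G}
We have $G(\omega)<0$ for every $\omega\ne0$.
\end{lemma}

\begin{proof}
If $Y=0$, then $X>0$ and $G=-kX<0$. If $Y>0$ and $\chi_1\chi_2=0$, then $X\le\alpha/2$, and so
\begin{equation*}
G\le\Big((1-\tau)\alpha+\frac{\tau\alpha}2-1\Big)Y=-a^2Y<0.
\end{equation*}
If $\chi_1=\chi_2=1$, then $X=1+a/2$. Using that $Y\le\beta$, we find
\begin{equation*}
G=(1-\tau)\frac a2y_1\chi_1'+\tau\frac a2Y-kX\le a^2\beta\Big(6+1-8\,\frac{1+a/2}{1+a}\Big)<0.\qedhere
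\end{equation*}
\end{proof}

From now on, $a$ is fixed so that Lemma~\ref{l.gap} holds, and $\kappa:=1-k$. For a small $\ep>0$, we set $L:=\log(1/\ep)$ and $\eta:=\sqrt{\kappa\ep}$, and we define the model by
\begin{equation}\label{e.model}
\pi_1:=(1-\alpha\ep)\delta_0+\alpha\ep\,\delta_1,\qquad\pi_2:=(1-\beta\ep)\delta_{-\eta}+\beta\ep\,\delta_{1-\eta},\qquad t:=\frac L\ep.
\end{equation}
In the rest of the section, $o(\cdot)$ refers to the limit $\ep\to0$.

\subsection{Lower bound on the free energy}

\begin{proposition}\label{p.lower}
We have $\displaystyle\liminf_{N\to\infty}\bar F_N(t,0)\ge\ep\inf_\cF\cC-o(\ep)$.
\end{proposition}

\begin{proof}
We say that $\sigma$ has type $(x,y)$ if $N\ep x$ entries of $\sigma_1$ equal $1$ and $N\ep y$ entries of $\sigma_2$ equal $1-\eta$. There are $(N+1)^2$ types. Let $Z_{x,y}$ be the contribution of one type to the integral in \eqref{e.FN0}. For $\sigma$ of this type,
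\begin{equation*}
t\xi\Big(\frac{\sigma\sigma^\intercal}N\Big)=V:=\ep Lx\big(\kappa+(1-2\eta)y\big),\qquad P_N(\{\sigma\})=e^{-N(S+I)}.
\end{equation*}
Here $S$ is the sum of the entropies of the Bernoulli laws with parameters $\ep x$ and $\ep y$. The quantity $I$ is the sum of their relative entropies with respect to the Bernoulli laws with parameters $\ep\alpha$ and $\ep\beta$. The first of these relative entropies equals
\begin{equation*}
\ep\alpha\,\ell\Big(\frac x\alpha\Big)+(1-\ep\alpha)\,\ell\Big(\frac{1-\ep x}{1-\ep\alpha}\Big),
\end{equation*}
and similarly for the second, so $I\ge\ep\,\cC(x,y)$. The type contains at most $e^{NS}$ configurations. For $\theta\in(0,1]$, the subadditivity of $z\mapsto z^\theta$ and the formula for the Gaussian Laplace transform give
\begin{equation}\label{e.frac}
\frac1{N\theta}\log\E Z_{x,y}^\theta\le-I-(1-\theta)\Big(V-\frac S\theta\Big).
\end{equation}

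Fix $m<\inf_\cF\cC$. If $\cC(x,y)>m$, we take $\theta=1$, and \eqref{e.frac} is at most $-\ep m$. The set $\{\cC\le m\}$ is compact and disjoint from $\cF$, so $x(\kappa+y)>x+y$ on it. Hence there are $\theta\in(1/2,1)$ and $\delta>0$ such that $x(\kappa+y)-(x+y)/\theta\ge\delta$ on this set. Moreover, $S=\ep L(x+y+o(1))$ uniformly on it. For these types, \eqref{e.frac} is at most $-(1-\theta)\ep L(\delta-o(1))$, which is below $-\ep m$ when $\ep$ is small.

For such $\ep$, Markov's inequality gives $\P[\log Z_{x,y}\ge-N\ep m+r]\le e^{-r/2}$ for every type and every $r\ge0$. A union bound then yields
\begin{equation*}
\E\log\sum_{x,y}Z_{x,y}\le-N\ep m+O(\log N).
\end{equation*}
Thus $\liminf_N\bar F_N(t,0)\ge\ep m$.
\end{proof}

\subsection{Upper bound on the initial condition}

We set $K:=L-L^{2/3}$ and $\gamma:=3\eta$.

\begin{proposition}\label{p.majorant}
Let $(x,y)\in[0,2]\times[0,1]$. Uniformly over $q\in\cQ_2$, we have
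\begin{equation*}
\frac{\psi(q)}\ep\le\cC(x,y)+o(1)+\int_0^1\Big(\gamma q_{11}+(\kappa+\gamma)q_{22}+x(q_{11}-K)_++y(q_{22}-K)_+\Big).
\end{equation*}
\end{proposition}

\begin{proof}
By continuity, we may assume that $q$ is as in \eqref{e.step}. We write $\bar q:=\int_0^1q$, and note that
\begin{equation}\label{e.qbar}
\sum_{j=0}^n\zeta_j(q_j-q_{j-1})=q_n-\bar q.
\end{equation}
The operators $T_j$ in \eqref{e.T} are increasing and homogeneous of degree one. They are also superadditive, $T_j(Y+Y')\ge T_jY+T_jY'$. This is the reverse Minkowski inequality for $j\ge1$, and its limit as the exponent tends to zero for $j=0$. The proof has three steps.

\medskip

\noindent\emph{Step 1.} We show that, uniformly over scalar step paths $q$ and $b\in(0,4\ep]$,
\begin{equation}\label{e.scalar}
\log T\big[1+be^{\sqrt2W-q_n}\big]\ge(1-o(1))\,b',\qquad\text{where }b':=b\exp\Big(-\int_0^1(q-K)_+\Big).
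\end{equation}
The left side equals $\log(1+b)-\psi_\pi(q)$ for $\pi=(\delta_0+b\delta_1)/(1+b)$, so it is decreasing in $q$. We may thus replace $q$ by $\max(q,K)$, and write $g_0=\sqrt Kz+g_0'$ with $z$ standard Gaussian and independent of $g_0'$. Conditionally on $z$, we apply superadditivity to the averages over $g_0',g_1,\ldots,g_n$. We have $T_je^{\sqrt2g_j}=e^{\zeta_j(q_j-q_{j-1})}$ for $j\ge1$, and the average over $g_0'$ contributes a factor $1$. By \eqref{e.qbar}, the left side of \eqref{e.scalar} is therefore at least
\begin{equation*}
\E\log\big(1+b'e^{\sqrt{2K}z-K}\big)\ge\E\Big[\frac{b'e^{\sqrt{2K}z-K}}{1+b'e^{\sqrt{2K}z-K}}\Big]=b'\,\E\Big[\frac1{1+b'e^{\sqrt{2K}z+K}}\Big],
\end{equation*}
where the equality is a shift of $z$. The last expectation tends to $1$ uniformly, since
\begin{equation*}
b'e^{\sqrt{2K}z+K}\le4\exp\big(-L^{2/3}+\sqrt{2L}\,|z|\big).
\end{equation*}

\medskip

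\noindent\emph{Step 2.} We return to $D=2$, and recenter the spin at its most likely value $\sigma_\circ:=(0,-\eta)$. With $\Sigma_j:=q_j-q_{j-1}$, a Gaussian shift gives, for positive functions $Y$,
\begin{equation*}
T_j\big[e^{\sqrt2g_j\cdot\sigma_\circ}Y(g_j)\big]=e^{\zeta_j\sigma_\circ\cdot\Sigma_j\sigma_\circ}\,T_j\big[Y(g_j+\sqrt2\zeta_j\Sigma_j\sigma_\circ)\big].
\end{equation*}
We apply this at each level and use \eqref{e.qbar}. Writing the spin as $\sigma_\circ+v$, we obtain
\begin{equation*}
\psi(q)=\eta^2\bar q_{22}-\log T\Big[\sum_{v\in\{0,1\}^2}P_1(\{\sigma_\circ+v\})\,e^{\sqrt2W\cdot v-v\cdot q_nv-2v\cdot\bar q\sigma_\circ}\Big].
\end{equation*}
We drop the term $v=(1,1)$. For $v=(1,0)$ and $v=(0,1)$, the quantity $-2v\cdot\bar q\sigma_\circ$ equals $2\eta\bar q_{12}$ and $2\eta\bar q_{22}$ respectively. Both are at least $-\eta\tr\bar q$. Since $-\log P_1(\{\sigma_\circ\})=\ep(\alpha+\beta)+o(\ep)$, it follows that
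\begin{equation*}
\psi(q)\le\ep(\alpha+\beta)+o(\ep)+\kappa\ep\,\bar q_{22}-\log T[1+A_1+A_2],
\end{equation*}
where
\begin{equation*}
A_1:=\alpha\ep\,e^{-\eta\tr\bar q}e^{\sqrt2W_1-(q_n)_{11}},\qquad A_2:=\beta\ep\,e^{-\eta\tr\bar q}e^{\sqrt2W_2-(q_n)_{22}}.
\end{equation*}

\medskip

\noindent\emph{Step 3.} By superadditivity and the concavity of the logarithm,
\begin{equation*}
\log T[1+A_1+A_2]\ge\tfrac12\log T[1+2A_1]+\tfrac12\log T[1+2A_2].
\end{equation*}
Each term on the right involves only one of the scalar paths $q_{11},q_{22}$, so Step~1 applies. With $\Lambda_d:=\eta\tr\bar q+\int_0^1(q_{dd}-K)_+\ge0$, we get
\begin{equation*}
\frac{\psi(q)}\ep\le\alpha(1-e^{-\Lambda_1})+\beta(1-e^{-\Lambda_2})+\kappa\bar q_{22}+o(1).
\end{equation*}
To conclude, we use the identity $\alpha(1-e^{-\Lambda})=\min_{x\ge0}\{\alpha\ell(x/\alpha)+x\Lambda\}$, the same identity for $\beta$, and the bound $\eta(x+y)\le\gamma$.
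\end{proof}

\subsection{Upper bound on the viscosity solution}

The next lemma propagates bounds of the form just obtained.

\begin{lemma}[A family of supersolutions]\label{l.super}
Let $p_1,p_2:\{0,1\}^n\to[0,1]$ be affine functions with non-negative coefficients. Let $c$ be a polynomial on $\{0,1\}^n$ of degree at most two, whose quadratic coefficients are non-negative. Define
\begin{equation*}
v(s,q):=\int_0^1\max_{\{0,1\}^n}\big\{c+sp_1p_2+p_1q_{11}(u)+p_2q_{22}(u)\big\}\,\d u.
\end{equation*}
If $f(s_0,\cdot)\le v(0,\cdot)$ for some $s_0\ge0$, then $f(s_0+s,\cdot)\le v(s,\cdot)$ for every $s\ge0$.
\end{lemma}

\begin{proof}
For $\lambda>0$, we set
\begin{equation*}
h(s,r_1,r_2):=\frac1\lambda\log\sum_{\{0,1\}^n}e^{\lambda(c+sp_1p_2+p_1r_1+p_2r_2)},\qquad v_\lambda(s,q):=\int_0^1h(s,q_{11},q_{22}).
\end{equation*}
Then $v\le v_\lambda\le v+n/\lambda$. The first and second derivatives of $h$ are bounded, so $v_\lambda$ is Lipschitz and Fr\'echet differentiable. The Gibbs measure $\mu$ on $\{0,1\}^n$ associated with $h$ has ferromagnetic pair interactions, and $p_1,p_2$ are increasing. The FKG inequality \cite{FKG} gives
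\begin{equation*}
\dr_sh=\mu(p_1p_2)\ge\mu(p_1)\mu(p_2)=\dr_{r_1}h\,\dr_{r_2}h,\qquad\dr_{r_i}\dr_{r_j}h=\lambda\operatorname{Cov}_\mu(p_i,p_j)\ge0.
\end{equation*}
By the second inequality, $\dr_qv_\lambda(s,q)$ is a diagonal path in $\cQ$, with entries in $[0,1]$. By the first inequality and Theorem~\ref{t.CX}(1), we have $\dr_sv_\lambda\ge\sH(\dr_qv_\lambda)$.

Suppose that $v_\lambda-\phi$ has a local minimum at $(s,q)$, with $s>0$. At this point $\dr_s\phi=\dr_sv_\lambda$. Since every direction in $\cQ_2$ is admissible, we also have $\dr_qv_\lambda-\dr_q\phi\in\cQ_2^*$. Therefore $\dr_s\phi\ge\sH(\dr_qv_\lambda)\ge\sH(\dr_q\phi)$, and $v_\lambda$ is a supersolution. We compare it with $f(s_0+\cdot,\cdot)$ by Theorem~\ref{t.CX}(3), and let $\lambda$ tend to infinity.
\end{proof}

\begin{proposition}\label{p.upper}
We have $f(t,0)\le\frac\ep2\big(\cC(x_1,y_1)+\cC(x_2,y_2)\big)+o(\ep)$.
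\end{proposition}

\begin{proof}
For $i\in\{1,2\}$, consider the following functions of $(\chi_i,\chi_i')\in\{0,1\}^2$:
\begin{gather*}
p_1^i:=\ep(\gamma+x_i\chi_i),\qquad p_2^i:=\ep(\kappa+\gamma+y_i\chi_i'),\\
c^i:=\ep\,\cC(x_i,y_i)+o(\ep)-\ep K(x_i\chi_i+y_i\chi_i'),
\end{gather*}
where $o(\ep)$ is the constant error term from Proposition~\ref{p.majorant}. That proposition states that $\psi(q)\le\int_0^1\max\{c^i+p_1^iq_{11}+p_2^iq_{22}\}$. With $s_0:=(1-\tau)t$, Lemma~\ref{l.super} gives
\begin{equation*}
f(s_0,q)\le\int_0^1\max_{\chi_i,\chi_i'}\big\{c^i+s_0p_1^ip_2^i+p_1^iq_{11}+p_2^iq_{22}\big\}\qquad(i=1,2).
\end{equation*}
We average these two inequalities. The two maxima involve disjoint variables, so their average is a maximum over $\omega\in\{0,1\}^4$. It has the form $v(0,q)$ of Lemma~\ref{l.super}, with
\begin{equation*}
c=\frac12\sum_{i=1}^2\big(c^i+s_0p_1^ip_2^i\big),\qquad p_1=\ep(\gamma+X),\qquad p_2=\ep(\kappa+\gamma+Y).
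\end{equation*}
A second application of the lemma gives $f(t,0)\le\max_\omega\{c+\tau tp_1p_2\}$. Recalling that $t=L/\ep$ and $\kappa=1-k$, we compute
\begin{equation*}
c+\tau tp_1p_2=\frac\ep2\sum_{i=1}^2\cC(x_i,y_i)+o(\ep)+\ep L\Big(G(\omega)+\Big(1-\frac KL\Big)(X+Y)+O(\gamma)\Big).
\end{equation*}
For $\omega=0$, the last term is $O(\ep L\gamma)=o(\ep)$. For $\omega\ne0$, it is negative when $\ep$ is small, by Lemma~\ref{l.G} and because $K/L\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.false}]
By Lemma~\ref{l.gap} and Propositions~\ref{p.lower} and~\ref{p.upper}, the model \eqref{e.model} satisfies $f(t,0)<\liminf_N\bar F_N(t,0)$ for every sufficiently small $\ep$.
\end{proof}

\begin{remark}
In \cite{M21}, the equation of the bipartite model is posed on pairs of scalar paths. Our supersolutions depend only on $(q_{11},q_{22})$, so the same proof applies to that formulation.
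\end{remark}

\section{Geometric convexity of the initial condition}\label{s.geom}

The aim of this section is to prove Theorem~\ref{t.geom}. We first establish two monotonicity properties of the Parisi equation. We then use them to control the Hessian of $\psi_\pi$ in logarithmic coordinates.

Let $Q>0$, and let $\zeta:[0,Q]\to\R_+$ be a step function. Let $\phi:\R\to\R$ be smooth, even and convex, with bounded derivatives of all positive orders. Let $\Phi$ solve
\begin{equation}\label{e.parisi}
\dr_s\Phi+\dr_x^2\Phi+\zeta(s)(\dr_x\Phi)^2=0,\qquad\Phi(Q,\cdot)=\phi.
\end{equation}
On each interval where $\zeta$ is constant, $\Phi$ is given by the Cole--Hopf formula. It is even and convex in $x$, and its $x$-derivatives of positive order are bounded. We set
\begin{equation*}
m:=\dr_x\Phi,\qquad\cL:=\dr_s+\dr_x^2+2\zeta m\,\dr_x,
\end{equation*}
so that $\cL m=0$. Given $s_0\in(0,Q]$, let $P$ be the bounded solution of
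\begin{equation}\label{e.P}
\cL P=0\quad\text{on }[0,s_0]\times\R,\qquad P(s_0,\cdot)=m(s_0,\cdot)^2.
\end{equation}
It is even in $x$. We use the maximum principle in the following form. Let $v$ and $c$ be bounded, and let $I=\R$, or let $I=\R_+$ with $v$ odd in $x$. If $\cL v+cv\le0$ on $I$, and $v\ge0$ on $I$ at the final time, then $v\ge0$ on $I$ at all earlier times.

The first part of the next lemma is a version of the monotonicity in \cite{P05}.

\begin{lemma}\label{l.mono}
The following properties hold.
\begin{enumerate}
\item Let $(\tilde\zeta,\tilde\phi)$ be another such pair, with $\tilde\zeta\ge\zeta$, and $\tilde\phi'\ge\phi'$ on $\R_+$. For the same $s_0$, we have $\tilde P\ge P$.
\item If $\phi'''\le0$ on $\R_+$, then $x\mapsto P(0,x)/x^2$ is decreasing on $(0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Subscripts denote derivatives in $x$. We have $m_x\ge0$ on $\R$, and $m\ge0$ on $\R_+$.

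(1) The odd function $\tilde m-m$ satisfies
\begin{equation*}
\tilde\cL(\tilde m-m)+2\tilde\zeta m_x(\tilde m-m)=-2(\tilde\zeta-\zeta)mm_x\le0\quad\text{on }\R_+,
\end{equation*}
so $\tilde m\ge m\ge0$ on $\R_+$. The odd function $P_x$ solves $\cL P_x+2\zeta m_xP_x=0$, with final value $2mm_x$, so $P_x\ge0$ on $\R_+$. By parity,
\begin{equation*}
\tilde\cL(\tilde P-P)=-2(\tilde\zeta\tilde m-\zeta m)P_x\le0\quad\text{on }\R.
\end{equation*}
Since $\tilde m^2\ge m^2$ at time $s_0$, the claim follows.

(2) The odd function $m_{xx}$ solves $\cL m_{xx}+6\zeta m_xm_{xx}=0$, so $m_{xx}\le0$ on $\R_+$. Thus $m/x$ is non-negative and decreasing on $(0,\infty)$. The function $V:=P-m^2$ vanishes at time $s_0$ and solves $\cL V=-2m_x^2$, so $V\ge0$. Differentiating this equation gives
\begin{equation*}
\cL V_x+2\zeta m_xV_x=-4m_xm_{xx}\ge0\quad\text{on }\R_+,
\end{equation*}
so $V_x\le0$ on $\R_+$. Both terms in $P/x^2=(m/x)^2+V/x^2$ are therefore decreasing.
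\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.geom}]
If $\pi=\delta_{\pm1}$, then $\psi_\pi(q)=\int_0^1q$ and the result is clear. Otherwise, up to a reflection, $\d\pi$ is proportional to $e^{h\sigma}\,\d\nu(\sigma)$, with $\nu$ symmetric and $h\ge0$. In case (1), $\nu$ is uniform on $\{-1,1\}$. In case (2), $\nu=\pi$ and $h=0$.

We fix the points $\zeta_j$ in \eqref{e.step}, and view $\psi_\pi$ as a smooth function of $0<q_0<\cdots<q_n$. By the $L^1$ continuity of $\psi_\pi$ and of $(q,r)\mapsto\sqrt{qr}$, it suffices to show that this function is convex in $(\log q_0,\ldots,\log q_n)$. We proceed in three steps.

\medskip

\noindent\emph{Step 1.} We compute the first derivatives. Take $Q>q_n$, and let $\Phi$ solve \eqref{e.parisi} with
\begin{equation*}
\zeta(s):=|\{u\in[0,1):q(u)\le s\}|,\qquad\phi(x):=\log\int e^{x\sigma-Q\sigma^2}\,\d\nu(\sigma).
\end{equation*}
Since $\zeta=1$ on $[q_n,Q]$, we have $\Phi(q_n,x)=\log\int e^{x\sigma-q_n\sigma^2}\,\d\nu(\sigma)$. The Cole--Hopf formula then reproduces the recursion \eqref{e.T}, so that
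\begin{equation*}
\psi_\pi(q)=\log\int e^{h\sigma}\,\d\nu(\sigma)-\Phi(0,h).
\end{equation*}
Raising $q_j$ by a small $\delta$ lowers $\zeta$ by $\zeta_{j+1}-\zeta_j$ on $[q_j,q_j+\delta)$, and changes it nowhere else. To first order, this lowers $\Phi(q_j,\cdot)$ by $\delta(\zeta_{j+1}-\zeta_j)m(q_j,\cdot)^2$. The linearization of \eqref{e.parisi} is $\cL$, and therefore
\begin{equation}\label{e.first}
\dr_{q_j}\psi_\pi(q)=(\zeta_{j+1}-\zeta_j)\,p_j(q),
\end{equation}
where $p_j(q):=P(0,h)$, and $P$ solves \eqref{e.P} with $s_0=q_j$. For $i\ne j$, raising $q_i$ lowers $\zeta$ and does not change $s_0$. Lemma~\ref{l.mono}(1) gives
\begin{equation}\label{e.offdiag}
\dr_{q_i}p_j\le0\qquad(i\ne j).
\end{equation}

\medskip

\noindent\emph{Step 2.} We show that, for every $\lambda\ge1$,
\begin{equation}\label{e.scaling}
\lambda^2p_j(\lambda^2q)\ge p_j(q).
\end{equation}
Let $\Phi^\lambda$ and $P^\lambda$ be the functions associated with the path $\lambda^2q$ and the final time $\lambda^2Q$.

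In case (1), the function $\lambda^{-1}\Phi^\lambda(\lambda^2s,\lambda x)$ solves \eqref{e.parisi} with $\tilde\zeta=\lambda\zeta$ and $\tilde\phi'(x)=\tanh(\lambda x)$. The corresponding solution of \eqref{e.P} is $\tilde P(s,x)=P^\lambda(\lambda^2s,\lambda x)$. Since $\phi'=\tanh$ is concave on $\R_+$, both parts of Lemma~\ref{l.mono} apply, and
\begin{equation*}
p_j(\lambda^2q)=\tilde P(0,h/\lambda)\ge P(0,h/\lambda)\ge\lambda^{-2}P(0,h).
\end{equation*}
The last inequality is trivial when $h=0$.

In case (2), the function $\Phi^\lambda(\lambda^2s,\lambda x)$ solves \eqref{e.parisi} with the same $\zeta$, and with $\nu$ replaced by its image $\nu_\lambda$ under $\sigma\mapsto\lambda\sigma$. The corresponding solution of \eqref{e.P} is $\tilde P(s,x)=\lambda^2P^\lambda(\lambda^2s,\lambda x)$. For $x\ge0$, the number $\phi'(x)$ is the mean of the increasing function $\sigma\tanh(x\sigma)$ under the probability measure on $\R_+$ proportional to $\cosh(x\sigma)e^{-Q\sigma^2}\,\d\nu(\sigma)$. Write the density of $\nu$ as $e^{-U}$, where $U$ is convex and increasing on $\R_+$. The likelihood ratio of $\nu_\lambda$ to $\nu$ is proportional to $e^{U(\sigma)-U(\sigma/\lambda)}$, read as $+\infty$ beyond the support of $\nu$. It is increasing on $\R_+$. Hence $\tilde\phi'\ge\phi'$ on $\R_+$, and Lemma~\ref{l.mono}(1) gives $\tilde P(0,0)\ge P(0,0)$. This is \eqref{e.scaling}.

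\medskip

\noindent\emph{Step 3.} Let $M$ be the Hessian of $\psi_\pi$ in the variables $\log q_j$. By \eqref{e.first},
\begin{equation*}
M_{ij}=(\zeta_{j+1}-\zeta_j)\,q_i\,\dr_{q_i}(q_jp_j).
\end{equation*}
Its off-diagonal entries are non-positive by \eqref{e.offdiag}. Differentiating \eqref{e.scaling} at $\lambda=1$ shows that $\sum_iM_{ij}\ge0$ for each $j$. As $M$ is symmetric, for every vector $z$ we have
\begin{equation*}
z\cdot Mz=\sum_jz_j^2\sum_iM_{ij}-\sum_{i<j}M_{ij}(z_i-z_j)^2\ge0.\qedhere
\end{equation*}
\end{proof}

\section{Selection of the critical value}\label{s.select}

In this section, we work under the assumptions of Theorem~\ref{t.select}. To each critical point we attach a subsolution that starts below $\psi$ and reaches the critical value at $(t,q)$.

We write $q^\Delta$ for the diagonal part of a path $q$, and we identify a diagonal path with its entries $(q_1,\ldots,q_D)$. Products, quotients and square roots of diagonal paths are taken entry by entry. For diagonal $q$, the recursion \eqref{e.T} factorizes, so
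\begin{equation*}
\psi(q)=\sum_{d=1}^D\psi_{\pi_d}(q_d),\qquad\dr_q\psi(q)^\Delta=\big(\dr_q\psi_{\pi_d}(q_d)\big)_{d\le D}.
\end{equation*}
Let $\cB$ be the set of diagonal paths in $\cQ$ with entries in $[0,1]$. By Helly's theorem, every sequence in $\cB$ has a subsequence that converges almost everywhere, and in $L^2$, to an element of $\cB$.

Fix a diagonal $q'\in\cQ_2$, and set
\begin{equation}\label{e.data}
p:=\dr_q\psi(q')^\Delta\in\cB,\qquad w:=pq',\qquad\cE(b):=\psi(q')-\la p,q'\ra+\sum_{d=1}^D\int_0^1w_d\log\frac{p_d}{b_d}
\end{equation}
for $b\in\cB$. The integrand is taken to be zero where $w_d=0$. Since $w_d\log p_d\ge-q_d'$, the function $\cE$ takes values in $(-\infty,+\infty]$. It is finite at $p$, and lower semicontinuous on $\cB$ by Fatou's lemma.

\subsection{A concave minorant of the initial condition}

Geometric convexity bounds $\psi$ from below by a logarithmic tangent. The derivative of that tangent need not be an increasing path, so it is not suited to \eqref{e.H}. The following lemma gives a minorant whose slopes lie in $\cB$.

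\begin{lemma}\label{l.minorant}
For every diagonal $r\in\cQ_2$, there is $b\in\cB$ such that $\psi(r)\ge\la b,r\ra+\cE(b)$.
\end{lemma}

\begin{proof}
The coordinates can be treated separately, so we assume that $D=1$.

\medskip

\noindent\emph{Step 1.} We first prove a discrete version. We identify $\R^n$ with the functions that are constant on each interval $[(j-1)/n,j/n)$, and keep the $L^2$ scalar product. Let
\begin{equation*}
C_n:=\{0<x_1\le\cdots\le x_n\},\qquad B_n:=\{x\in C_n:x_n\le1\}.
\end{equation*}
Let $\Psi$ be a geometrically convex $C^1$ function on $C_n$ whose gradient takes values in $B_n$. In this step, $q'$ and $r$ belong to $C_n$, $p=\nabla\Psi(q')$ and $w=pq'$. We claim that, for some $b\in B_n$,
\begin{equation}\label{e.discrete}
\Psi(r)\ge\Psi(q')-\la p,q'\ra+\la b,r\ra+\la w,\log(p/b)\ra.
\end{equation}
Let $b$ minimize $\la b,r\ra-\la w,\log b\ra$ over $B_n$. A minimizer exists because this function tends to $+\infty$ as $b_1\to0$. With $\tilde r:=w/b$, the first-order condition is
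\begin{equation}\label{e.foc}
\la b'-b,r-\tilde r\ra\ge0\qquad\text{for every }b'\in B_n.
\end{equation}
We check that $\tilde r\in C_n$. If $b_j=b_{j+1}$, then $\tilde r_j\le\tilde r_{j+1}$ because $w$ is increasing. If $b_j<b_{j+1}$, we can slightly raise $b_j$, or slightly lower $b_{j+1}$, without leaving $B_n$. In this case \eqref{e.foc} gives $\tilde r_j\le r_j\le r_{j+1}\le\tilde r_{j+1}$.

Let $b'\in B_n$ be the average of $\nabla\Psi$ along the segment from $\tilde r$ to $r$. By \eqref{e.foc},
\begin{equation*}
\Psi(r)-\Psi(\tilde r)=\la b',r-\tilde r\ra\ge\la b,r-\tilde r\ra=\la b,r\ra-\la p,q'\ra.
\end{equation*}
The function $\lambda\mapsto\Psi((q')^{1-\lambda}\tilde r^\lambda)$ is continuous and midpoint convex on $[0,1]$, hence convex. Comparing it with its tangent at $0$ gives
\begin{equation*}
\Psi(\tilde r)-\Psi(q')\ge\la w,\log(\tilde r/q')\ra=\la w,\log(p/b)\ra.
\end{equation*}
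The sum of the last two displays is \eqref{e.discrete}.

\medskip

\noindent\emph{Step 2.} We pass to the limit. Let $q'^{(n)}$ and $r^{(n)}$ be obtained by averaging $q'$ and $r$ over the $n$ intervals and adding $1/n$. We apply Step~1 to these points and to
\begin{equation*}
\Psi(x):=\Big(1-\frac1n\Big)\psi(x)+\frac1n\int_0^1x,
\end{equation*}
which satisfies its assumptions. This yields $p^{(n)}$, $w^{(n)}$ and $b^{(n)}$. As $\dr_q\psi$ is Lipschitz, $p^{(n)}\to p$ in $L^2$. Along a subsequence, $q'^{(n)}$, $r^{(n)}$, $p^{(n)}$ and $b^{(n)}$ converge almost everywhere and in $L^2$. Let $b\in\cB$ be the limit of $b^{(n)}$.

Since $x\log x$ is continuous on $[0,1]$, we have $\int w^{(n)}\log p^{(n)}\to\int w\log p$. By Fatou's lemma, $\int w\log(1/b)\le\liminf_n\int w^{(n)}\log(1/b^{(n)})$. The other terms in \eqref{e.discrete} converge, and the lemma follows.
\end{proof}

\subsection{Lower bound on the viscosity solution}

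For $s\ge0$ and diagonal $r\in\cQ_2$, we define
\begin{equation}\label{e.u}
v(s,r):=\min_{b\in\cB}\Big\{\la b,r\ra+s\int_0^1\xi(b)+\cE(b)\Big\}.
\end{equation}
The minimum is attained by compactness, and $v$ is Lipschitz.

\begin{proposition}\label{p.sub}
We have $f(s,r)\ge v(s,r)$ for every $s\ge0$ and every diagonal $r\in\cQ_2$.
\end{proposition}

\begin{proof}
Let $C$ be the $L^1$ Lipschitz constant of $\psi$, and let $\delta>0$. For $s\ge0$ and arbitrary $r\in\cQ_2$, we set
\begin{equation*}
v_\delta(s,r):=v(s,r^\Delta+\delta\,\id)-D\delta-C|r-r^\Delta|_{L^1}.
\end{equation*}
This function is Lipschitz. By Lemma~\ref{l.minorant},
\begin{equation*}
v_\delta(0,r)\le\psi(r^\Delta)-C|r-r^\Delta|_{L^1}\le\psi(r).
\end{equation*}
We show that $v_\delta$ is a subsolution. Theorem~\ref{t.CX}(3) then gives $v_\delta\le f$, and we conclude by letting $\delta$ tend to zero.

\medskip

\noindent\emph{Step 1.} We show that the minimizer in \eqref{e.u} at $(s,r^\Delta+\delta\,\id)$ is unique. Let $b$ and $b'$ be two minimizers. Then $\sqrt{bb'}\in\cB$, and $\cE(\sqrt{bb'})=\frac12(\cE(b)+\cE(b'))$. The inequality between the arithmetic and geometric means, applied to each monomial in \eqref{e.ms}, gives
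\begin{equation*}
\xi(\sqrt{bb'})\le\tfrac12\big(\xi(b)+\xi(b')\big).
\end{equation*}
The same inequality holds for the linear term, and it is strict there unless $b=b'$, because $\delta>0$. Hence $b=b'$.

\medskip

\noindent\emph{Step 2.} Suppose that $v_\delta-\phi$ has a local maximum at $(s,r)$, with $s>0$, and let $b$ be the minimizer of Step~1. Let $\theta\in\R$, and let $y\in\cQ_2$ be diagonal. For small $\lambda>0$, let $b_\lambda$ be the minimizer associated with $(s+\lambda\theta,r+\lambda y)$. The term $|r-r^\Delta|_{L^1}$ is unchanged by this perturbation, so
\begin{equation*}
v_\delta(s+\lambda\theta,r+\lambda y)-v_\delta(s,r)\ge\lambda\Big(\theta\int_0^1\xi(b_\lambda)+\la b_\lambda,y\ra\Big).
\end{equation*}
By compactness, lower semicontinuity and uniqueness, $b_\lambda\to b$ as $\lambda\to0$. At the point $(s,r)$, we deduce that
\begin{equation*}
\dr_s\phi=\int_0^1\xi(b),\qquad\la\dr_q\phi-b,y\ra\ge0\quad\text{for every diagonal }y\in\cQ_2.
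\end{equation*}
Let $\mu\in\cQ_2$ be such that $\mu-\dr_q\phi\in\cQ_2^*$. For every $y\in\cQ_2$, we have $\la\mu^\Delta-b,y\ra=\la\mu-b,y^\Delta\ra\ge0$. Thus $\mu^\Delta-b\in\cQ_2^*$. Since $\bar\xi$ depends only on the diagonal, Theorem~\ref{t.CX}(1) gives
\begin{equation*}
\int_0^1\bar\xi(\mu)=\sH(\mu^\Delta)\ge\sH(b)=\int_0^1\xi(b)=\dr_s\phi.
\end{equation*}
Taking the infimum over $\mu$ yields $\sH(\dr_q\phi)\ge\dr_s\phi$.
\end{proof}

We now take $q'$ from a critical point. For Corollary~\ref{c.overlap}, we also allow a change in $\xi$. Let $\xi_1$ be the sum of some of the terms of the series in \eqref{e.ms}. For $\theta>0$, let $f^\theta$ be the solution of \eqref{e.hj} with $\xi$ replaced by $\xi^\theta:=\xi+(\theta-1)\xi_1$.

\begin{proposition}\label{p.tangent}
Let $t\ge0$, let $q\in\cQ_2$ be diagonal, and let $(q',p)$ be a critical point of the functional $\cJ_{t,q}$ associated with $\xi$. For every $\theta>0$,
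\begin{equation*}
f^\theta(t,q)\ge\cJ_{t,q}(q',p)+t\log\theta\int_0^1\xi_1(p).
\end{equation*}
\end{proposition}

\begin{proof}
The function $\nabla\xi$ takes diagonal values, so $q'$ is diagonal by \eqref{e.crit}. Replacing $p$ by $p^\Delta$ changes neither $\nabla\xi(p)$ nor the right side of the claimed inequality. We may thus use the notation \eqref{e.data}. Writing $p^\bk:=\prod_dp_d^{k_d}$, we get from \eqref{e.crit} that
\begin{equation}\label{e.w}
w_d=p_dq_d+t\sum_\bk\mathsf c_\bk k_dp^\bk.
\end{equation}
Let $b\in\cB$ be such that $\cE(b)<\infty$. Then $b_d>0$ almost everywhere on $\{w_d>0\}$. We use the inequality $y\ge x+x\log(y/x)$, whose right side is read as zero when $x=0$. We apply it to each pair $(x,y)=(p_dq_d,b_dq_d)$, and to each pair formed by a term of $t\xi(p)$ and the corresponding term of $t\xi^\theta(b)$. Summing and using \eqref{e.w}, we obtain that almost everywhere,
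\begin{equation*}
b\cdot q+t\xi^\theta(b)\ge p\cdot q+t\xi(p)+t\xi_1(p)\log\theta+\sum_{d=1}^Dw_d\log\frac{b_d}{p_d}.
\end{equation*}
After integration, this reads
\begin{equation*}
\la b,q\ra+t\int_0^1\xi^\theta(b)+\cE(b)\ge\cJ_{t,q}(q',p)+t\log\theta\int_0^1\xi_1(p).
\end{equation*}
We minimize over $b$, and apply Proposition~\ref{p.sub} with $\xi^\theta$ in place of $\xi$.
\end{proof}

\subsection{Proofs of the remaining results}

\begin{proof}[Proof of Theorem~\ref{t.select}]
By Proposition~\ref{p.tangent} with $\theta=1$, every critical value of $\cJ_{t,q}$ is at most $f(t,q)$. By Theorem~\ref{t.known}, the limit of $\bar F_N(t,q)$ exists, is at least $f(t,q)$, and is itself a critical value. It is therefore equal to $f(t,q)$, and it is the largest critical value.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.overlap}]
Let $\xi_1$ be as above. For $\lambda>0$, let $G_N(\lambda)$ be the free energy \eqref{e.FN0} with $\xi$ replaced by $\xi^{\lambda^2}$. Its Hamiltonian is a sum of two independent fields, one of which is multiplied by $\lambda$. Gaussian integration by parts gives
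\begin{equation*}
G_N'(1)=2t\,\E\big\la\xi_1(\sigma\sigma'^\intercal/N)\big\ra_N.
\end{equation*}
Let $C:=t\xi_1(\id)$. Since $t\xi_1(\sigma\sigma^\intercal/N)\le C$, the exponent in \eqref{e.FN0} becomes convex in $\lambda$ after we add $NC\lambda^2$. Hence $G_N(\lambda)-C\lambda^2$ is concave, and
\begin{equation*}
G_N(\lambda)\le G_N(1)+(\lambda-1)G_N'(1)+C(\lambda-1)^2.
\end{equation*}
Let $G'$ be a subsequential limit of the bounded sequence $G_N'(1)$. By Theorem~\ref{t.select} and Proposition~\ref{p.tangent}, for every $\lambda>0$,
\begin{equation*}
2t\log\lambda\int_0^1\xi_1(p)\le f^{\lambda^2}(t,0)-f(t,0)\le(\lambda-1)G'+C(\lambda-1)^2.
\end{equation*}
Letting $\lambda$ tend to $1$ from both sides shows that $G'=2t\int_0^1\xi_1(p)$, and that $\lambda\mapsto f^{\lambda^2}(t,0)$ is differentiable at $1$.

If $\xi_1=\xi$, then $f^{\lambda^2}(t,0)=f(\lambda^2t,0)$, which gives the differentiability in $t$. If $\xi_1$ is a single term of the series, we obtain the convergence of the corresponding moment. The last assertion follows because the overlaps are bounded.
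\end{proof}

\end{document}
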